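# Boundary controllability of the Lagrangian Euler equations for every adiabatic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glass proved that, for adiabatic exponents $1<\gamma<5/3$, the non-isentropic Euler equations in Lagrangian coordinates can be driven to constant states by entropy solutions of small total variation. He conjectured that this fails for $\gamma>5/3$. We prove that it holds for every $\gamma\ge5/3$. This disproves the conjecture and also settles the monatomic case $\gamma=5/3$.

## 1. Results

On $0<x<L$ consider
$$\tau_t-v_x=0,\qquad v_t+P_x=0,\qquad \Big(\frac{P\tau}{\gamma-1}+\frac{v^2}2\Big)_t+(Pv)_x=0. \tag{1}$$
For a state $u=(\tau,v,P)$ with $\tau,P>0$, put
$$S(u)=\log(P\tau^\gamma),\qquad c(u)=\sqrt{\tau/(\gamma P)}.$$
Thus $c$ is the *reciprocal* of the Lagrangian sound speed. As in [5], an entropy solution is a weak solution in $L^\infty_tBV_x\cap\mathrm{Lip}_tL^1_x$ satisfying all convex entropy inequalities. Its traces at $x=0$ and $x=L$ are the controls.

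**Theorem 1.** Let $\gamma>1$ and $\eta>0$, and let $\bar u,u_1$ be constant states with $S(u_1)>S(\bar u)$. There are $\varepsilon,T>0$ such that, whenever
$$\|u_0-\bar u\|_\infty+TV(u_0)\le\varepsilon, \tag{2}$$
system (1) has an entropy solution with $u(0)=u_0$, $u(T)=u_1$ and $TV(u(t))\le\eta$ for all $t$.

**Previous results.** For $\gamma<5/3$ this is Glass's theorem [5, Theorem 2], the best result for (1) known to me, and I do not reprove it. Glass also treated all $\gamma$ in Eulerian coordinates [5], and the isentropic system [4]. Results for Temple systems [1], and for systems with nonzero speeds under linear degeneracy assumptions [7], do not apply to (1).

For $\gamma>5/3$, two merging weak shocks emit a shock of the opposite family. Bressan and Coclite [3] showed that this property prevents controllability for a class of $2\times2$ systems. Glass accordingly conjectured that Theorem 1 is false for $\gamma>5/3$ [5, Remark 1.2].

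**What is new** is the entire range $\gamma\ge5/3$. It follows from the next statement, in which the time does not depend on $\eta$.

**Theorem 2.** Let $\gamma\ge5/3$, $\eta>0$, and let $\bar u$ be a constant state. There is $\varepsilon>0$ such that every $u_0$ satisfying (2) is the initial value of an entropy solution that is constant at time $12Lc(\bar u)$ and satisfies $\|u(t)-\bar u\|_\infty\le\eta$ and $TV(u(t))\le\eta$ throughout.

**Idea of the proof.** A 3-shock crossing an increase of $S$ reflects a rarefaction. A tiny entropy increase, placed exactly where two 3-shocks merge, therefore suppresses the shock they would emit. A leading shock writes these increases, and a hierarchy of weak 1-shocks, the *erasers*, removes them afterwards. Erasing creates smaller 3-waves, which need smaller entropy increases, and this cascade ends in finite time. The required increases depend on the future, so we find them by a fixed point argument.

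The use of a leading shock fed by compression waves, with $x$ as evolution variable, comes from [4, 5], in the spirit of Coron's return method. Averaging the characteristic speeds is a Leray-type regularization, as in the work of Bhat–Fetecau and Norgard–Mohseni [9]. Interactions are estimated by Glimm's device of counting pairs of waves.

## 2. Preliminaries

From now on $\gamma\ge5/3$. After dilating $(t,x)$, assume $Lc(\bar u)=1$. A dot denotes $d/dx$.

### Shocks

The state $\Phi(U,k)=(\tau,v,P)$ behind a 3-shock running into a state $U$, and the slope $dt/dx=\sigma(U,k)$ of the shock, are given for $0<k<1/\gamma$ by
$$P=P_U\frac{1+\gamma k}{1-\gamma k},\quad \tau=\tau_U\frac{1-k}{1+k},\quad v=v_U+\sigma(P-P_U),\quad \sigma^2=c(U)^2\frac{1-\gamma k}{1+k}.$$
Since $c(\Phi)^2=\sigma^2(1-k)/(1+\gamma k)$, we have $c(\Phi)<\sigma<c(U)$.

**Lemma 1.** A BV weak solution of (1), with values in a compact set of states, satisfies all convex entropy inequalities if $P$ increases in time across its nonstationary jumps.

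*Proof.* By the BV chain rule, entropy is produced only on the jump set. Stationary jumps are contacts and produce none. Consider a 3-shock and a convex entropy $\mathcal E$. In conservative variables, the $k$-derivative of the dissipation is
$$\partial_k(1/\sigma)\,[\mathcal E(U)-\mathcal E(\Phi)-D\mathcal E(\Phi)(U-\Phi)]\ge0.$$
The dissipation vanishes at $k=0$. The case of 1-shocks is symmetric. ∎

Let $e_0=(1,0,0)$ and $e_\pm=(-c^2,\pm c,1)$. At the state $\Phi$, write $\Phi_k=\mu_0e_0+\mu_+e_++\mu_-e_-$. Differentiation gives $\partial_kS>0$, $\partial_kP>0$, and
$$\frac{\partial_kv}{\partial_kP}=\sigma\frac{2-(\gamma-1)k}{2(1+k)},\qquad
1-\Big(\frac{\partial_kv}{c\,\partial_kP}\Big)^2=\frac{(3\gamma-5)(\gamma+1)k^2-(4+\gamma(\gamma-1)^2)k^3}{4(1+k)^2(1-k)}.$$
Hence, for small $k>0$,
$$\mu_0>0,\quad\mu_+>0,\qquad \mu_->0\ \text{ if }\gamma>\tfrac53,\qquad \mu_-<0\ \text{ if }\gamma=\tfrac53. \tag{3}$$

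Fix $k_0>0$ so small that (3) holds and $V_0=\Phi(\bar u,k_0)$ satisfies $|V_0-\bar u|\le\eta/2$. Put $c_0=c(V_0)$ and $\sigma_0=\sigma(\bar u,k_0)$. Fix $\varsigma\in(0,c_0/2)$ with
$$c_0+3\varsigma<\sigma_0<1/L-3\varsigma.$$

**Constants.** The symbol $C_0$ denotes constants depending only on $\gamma,\bar u,k_0$. A large constant $C_1$ will be fixed in terms of these, and $C$ denotes constants that may also depend on $C_1$. We then take $\alpha>0$ small and set $\varepsilon=\alpha^7$. Finally, $N\ge3$ is arbitrary and $h>0$ is small in terms of $\alpha$ and $N$, with $10h<2^{-N-4}$. The constants $C_0,C_1,C$ do not depend on $\alpha,N,h$.

### The solution ahead of the leading shock

Extend $u_0$ by $\bar u$, and let $U$ be the front tracking solution on the line. We use these standard facts [2, Chapter 7]. The function $U$ is an entropy solution. Its approximations stay within $C_0\varepsilon$ of $\bar u$, and have variation at most $C_0\varepsilon$ along every Lipschitz curve with $|dt/dx|\le\sigma_0+2\varsigma$. Indeed, these curves are space-like when the speed of nonphysical fronts is chosen just above the characteristic speeds.

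Let $U_h$ be a space-time mollification of $U$ at scale $h$. It inherits these bounds. Consequently
$$\int_0^L|\nabla U_h(\beta(x),x)|\,dx\le C_0\varepsilon\quad\text{if }\beta\ge\tfrac12,\ |\dot\beta|\le\sigma_0+\varsigma. \tag{4}$$
To see this, approximate $\beta$ uniformly by zigzags with slopes $\pm(\sigma_0+2\varsigma)$. Each slope occurs with a local frequency bounded below.

## 3. Regularized flows

Let $\phi(t)=h^{-1}\phi_1(t/h)$, where $\phi_1\ge0$ is smooth, even, supported in $[-1,1]$ and has integral one. Put $K(t)=\int_t^\infty\phi$, so that $K(0)=1/2$. All convolutions below are in $t$.

For each $x$, let $\rho_\pm(x)$ be nonnegative, compactly supported measures in $t$, of small mass. They represent pressure increments carried by 3-waves ($+$) and 1-waves ($-$). Put $\rho=\rho_++\rho_-$ and $J=\rho_+-\rho_-$.

Let $W^\infty=(\tau^\infty(x),v^\infty,P^\infty)$ be close to $V_0$, with $\tau^\infty\in C^1$ and $v^\infty,P^\infty$ constant. Define $W=(\tau,v,P)$ and $c=c(W)$ by
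$$P=P^\infty-K*\rho,\qquad \tau=\tau^\infty+K*(c^2\rho),\qquad v=v^\infty-K*(cJ). \tag{5}$$
The middle equation is linear: $\tau=\tau^\infty+\mathcal L\tau$, where
$$\mathcal Lf=K*\frac{f\rho}{\gamma P}.$$
The operator $\mathcal L$ is positive and has norm at most $1/2$ on bounded functions. The value $\mathcal Lf(t)$ depends only on $f|_{[t-h,\infty)}$. So $W$ is well defined, $P$ is nondecreasing in $t$, and $c$ is nonincreasing in $t$. Write $W^{\rm in}(x)=W(-\infty,x)$.

### Interaction terms

Under integrals write $c=c(t)$, $c'=c(t')$ and $\phi=\phi(t-t')$. Let $i,i'$ range over $\pm$, and define
$$Q(dt)=\sum_{i,i'}\rho_i(dt)\int\phi\,|ic-i'c'|\,\rho_{i'}(dt'),\qquad
G_i(t)=\sum_{i'}\int\phi\,(ic-i'c')(\gamma c^2+c'^2)\,\rho_{i'}(dt').$$

Put $\kappa(t,t')=(\gamma c^2+c'^2)/(2\gamma P(t)c)$. Taylor's formula gives
$$\kappa(t,t')-\kappa(t',t)=B_1\,(\tau(t)-\tau(t'))+B_2\,(P(t)-P(t')),$$
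where $B_1,B_2$ are smooth functions of the two states. By (5), this difference equals $\int\omega\,\rho(dt'')$, with
$$\omega(t,t',t'')=\big(K(t-t'')-K(t'-t'')\big)\big(B_1c(t'')^2-B_2\big).$$
Set
$$H(t'')=\frac12\sum_i\iint\phi\,(c-c')\,\omega\,\rho_i(dt)\rho_i(dt'),$$
$$M(t)=\int\phi\,(c+c')\big(\kappa(t,t')+\kappa(t',t)\big)\,\rho_+(dt')\ \ge0.$$
These definitions give
$$|G_i|\rho_i+M\rho_-\le C_0Q,\qquad |H(t)|\le C_0Q([t-2h,t+2h]). \tag{6}$$

Write $O_*(\delta)$ for a measure $\mu$ with $|\int\zeta\,d\mu|\le C\delta\,\mathrm{Lip}(\zeta)$ for all Lipschitz $\zeta$. Such a measure has total mass zero and satisfies $\int|\mu((t,\infty))|\,dt\le C\delta$. We have
$$-\sum_i\frac{iG_i\rho_i}{2\gamma Pc}=-H\rho-M\rho_-+O_*(hQ(\mathbb R)). \tag{7}$$
To check this, test against $\zeta$. In the terms with $i=i'$, symmetrize in $(t,t')$ and move the argument of $\zeta$ to $t''$. In the terms with $i\ne i'$, move it to the variable of $\rho_-$. Each move has length at most $2h$.

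### Evolution in $x$

Suppose now that
$$\partial_x\rho_\pm\pm\partial_t(c\rho_\pm)=F_\pm,\qquad F=F_++F_-,$$
with measures $F_\pm$ weakly continuous in $x$. Then $W$ is $C^1$. Put $D_\pm=\partial_x\pm c\partial_t$. Differentiating (5) gives
$$P_x=-\phi*(cJ)-K*F,\qquad \tau_x=\dot\tau^\infty+\phi*(c^3J)+K*\Big(c^2F+\sum_i2c\,(D_ic)\rho_i\Big). \tag{8}$$
Since $2\gamma Pc\,D_ic=D_i\tau-\gamma c^2D_iP$, it follows that
$$2\gamma Pc\,D_ic=a-G_i, \tag{9}$$
where $a$ does not depend on $i$ and solves
$$a=\mathcal La+\dot\tau^\infty+\int K(t-t')(\gamma c^2+c'^2)F(dt')-\Gamma,\qquad \Gamma=K*\frac{\sum_iG_i\rho_i}{\gamma P}. \tag{10}$$
Away from the waves, $a=\tau S_x/\gamma$. Finally define
$$\mathcal M=\partial_x(cJ)+\partial_t(c^2\rho)=\sum_ii\,(cF_i+\rho_iD_ic).$$
By (7) and (9),
$$\mathcal M=c(F_+-F_-)+\frac{aJ}{2\gamma Pc}-H\rho-M\rho_-+O_*(hQ(\mathbb R)). \tag{11}$$

**Lemma 2.** Consider such flows with $h\to0$ and $W\to u$ in $L^1_{\rm loc}$. If $F((t,\infty))$ and $\mathcal M((t,\infty))$ tend to zero in $L^1_{\rm loc}$ of an open set, then $u$ is a weak solution of (1) there.

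*Proof.* Define $W^\sharp$ by the right sides of (5), with $K$ replaced by $1_{(-\infty,0)}$ and $c$ unchanged. Then $W=\phi*W^\sharp$ and $W^\sharp\to u$. Moreover,
$$P^\sharp_t=\rho,\qquad \tau^\sharp_t=-c^2\rho,\qquad v^\sharp_t=cJ,$$
$$P^\sharp_x=-cJ-F((t,\infty)),\qquad v^\sharp_x=-c^2\rho-\mathcal M((t,\infty)).$$
This gives the first two equations of (1).

For a bounded function $f$ and a bounded measure $\mu$, evenness of $\phi$ gives $f(\phi*\mu)-(\phi*f)\mu=O(h)$ in distributions. Hence, up to terms tending to zero,
$$\Big(\frac{P^\sharp\tau}{\gamma-1}+\frac{v^\sharp v}2\Big)_t+(P^\sharp v)_x
=\frac{(\tau-Pc^2)\rho}{\gamma-1}+vcJ-vcJ-Pc^2\rho.$$
The right side vanishes because $\tau=\gamma Pc^2$. ∎

## 4. The fixed point space

### Erasers

Put $\alpha_n=4^{-n}\alpha$ and $s_n=7-2^{-n}$ for $n\ge0$, and $\alpha_n=\alpha$ for $n<0$. For $0\le n<N$, introduce one eraser $j$ of *class* $n(j)=n$ for each odd multiple $\xi_j$ of $2^{-n-4}$ in $[6,9]$. The numbers $\xi_j$ are more than $10h$ apart, and $\sum_j\alpha_{n(j)}\le C_0\alpha$.

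Let $0\le\psi_n\le1$ be Lipschitz, supported in $[s_n,s_{n+1}]$, and equal to one on the middle half of that interval.

### Unknowns

Let $\mathcal K$ be the closed convex set, in the uniform norm, of tuples
$$Y=\big(b,\lambda_\pm,(\ell_j),(q_n)_{0\le n\le N},y_\pm,w,W^0\big)$$
with the following properties.

- The functions $b,\lambda_\pm$ are continuous on $[-1,12]\times[0,L]$, and are extended constantly in $t$. The functions $\ell_j,q_n,y_\pm,w$ are continuous on $[0,L]$.
- The function $b$ is nonincreasing and $h^{-1}$-Lipschitz in $t$, and $|b-c_0|\le\varsigma$.
- The *rates* $\lambda_\pm,\ell_j,q_n,y_\pm,w$ take values in $[0,\Theta]$, where $\Theta$ is chosen in Section 5.
- $W^0$ is a constant state with $|W^0-V_0|\le\sqrt\alpha$.

Let $Y_0$ be the point with $b=c_0$, $W^0=V_0$ and all rates zero.

When $\int w\le2\alpha^5$, define the leading shock $t=\beta(x)$ and the state $V$ behind it by
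$$k=k_0+\int_0^xw,\qquad\beta(0)=1,\qquad\dot\beta=\sigma(U_h(\beta,x),k),\qquad V=\Phi(U_h(\beta,x),k).$$
Then $|\dot\beta-\sigma_0|\le\varsigma$ and $1\le\beta\le2$. Write $\dot U=\frac d{dx}U_h(\beta(x),x)$.

### Geometry

A *$\pm$ curve* is a solution of $dt/dx=\pm b$. Along either kind, $t-\beta$ decreases at rate at least $\varsigma$. As $x$ increases, $+$ curves approach one another and $-$ curves move apart, because $b$ is nonincreasing in $t$.

Let $\xi(t,x)$ be the value at $x=0$ of the $-$ curve through $(t,x)$. It is increasing and 1-Lipschitz in $t$. Since $b<1/L$, the function
$$s=\xi-2x/L$$
is nonincreasing in $x$ along both kinds of curves.

Put $\Omega_n=\{s\ge s_n\}$ for $n\ge0$, and let $\Omega_n$ be the whole strip for $n<0$. We also write $\Omega_n$ for its section at a given $x$. Choose Lipschitz functions $\chi_n$ of $s$ with $1_{\Omega_{n-2}}\le\chi_n\le1_{\Omega_{n-3}}$.

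Let $A_j(x)$ be the $-$ curve from $\xi_j$, and put $A_j'=A_j+3h$. Call $j$ *active* at $x$ if $\psi_{n(j)}(s(A_j))>0$. Since $s(A_j)=\xi_j-2x/L$, each class has at most five active erasers, and at least one with $\psi_n=1$.

### Waves

For an eraser of class $n$, define its shedding rate and its strength by
$$r_j=C_1\psi_n(s(A_j))\,q_n/\alpha_n^2,\qquad m_j=\alpha_n-\int_0^x(r_j+\ell_j). \tag{12}$$
Put $\lambda^*=h^{-1}\min\{1,(\beta-t)_+/h\}$ and $\mathcal T_\pm\mu=\partial_x\mu\pm\partial_t(b\mu)$. Writing $\rho^\circ_\pm=d_\pm+g_\pm$, solve
$$\begin{aligned}
\mathcal T_\pm d_\pm&=-\lambda_\pm d_\pm-y_\pm\delta_\beta,&d_\pm(L)&=0,\\
\mathcal T_+g_+&=-(\lambda_++\lambda^*)g_++\lambda_-\rho_-^\circ+\textstyle\sum_j\ell_j\delta_{A_j},&g_+(0)&=0,\\
\mathcal T_-g_-&=-(\lambda_-+\lambda^*)g_-+\lambda_+\rho_+^\circ+\textstyle\sum_jr_j\delta_{A_j'},&g_-(0)&=0.
\end{aligned} \tag{13}$$
Duhamel's formula gives unique nonnegative solutions. They depend continuously on $Y$ in the bounded Lipschitz norm, uniformly in $x$. Set
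$$\rho_+=\rho_+^\circ,\qquad\rho_-=\rho_-^\circ+\sum_jm_j\delta_{A_j},\qquad W^\infty=W^0+C_1e_0\int_0^xq_N .$$

Thus mass travels along $\pm$ curves. It *flips* from one family to the other through $\lambda_\pm$ and $\ell_j$, and erasers *shed* it at rates $r_j$. It is removed at or below the leading shock at rates $R_\pm=y_\pm\delta_\beta+\lambda^*g_\pm$. With $R=R_++R_-$, the total source is
$$F=\sum_jr_j(\delta_{A_j'}-\delta_{A_j})-R. \tag{14}$$

The measures $d_\pm(0)$ lie in $[1,3]$. Their descendants, the *early* mass, lie in $0\le t\le4$. The erasers and their descendants lie in $5\le t\le10+3h$.

Define the flip measure
$$\mathfrak f=\Big(\lambda_+\rho_+^\circ+\lambda_-\rho_-^\circ+\sum_j\ell_j\delta_{A_j}\Big)dx,$$
and let $\mathfrak f_{\rm e}=\mathfrak f(\{t<9/2\})$ be the mass of early flips. The *birth measure* $\nu$ is the sum of $\mathfrak f$, the shed mass $\sum_jr_j\delta_{A_j'}dx$, and the initial masses $d_\pm(0)$. By Duhamel's formula, $\rho^\circ=\rho^\circ_++\rho^\circ_-$ is bounded by the measure obtained by transporting each birth along its curve without loss.

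### The open set

Let $\mathcal O\subset\mathcal K$ be defined by the following inequalities, for all $j$ and $0\le n\le N$:
$$\begin{gathered}
\int_0^Lq_n<\alpha_n^6,\qquad \int\chi_n\,d\mathfrak f<\alpha^{-1/2}\alpha_n^6,\qquad\int_0^L\ell_j<\tfrac14\alpha_{n(j)},\\
\|d_+(0)\|+\|d_-(0)\|+\mathfrak f_{\rm e}+\int_0^Lw<\alpha^5.
\end{gathered} \tag{15}$$
It is relatively open and contains $Y_0$.

Only erasers of class at least $n-1$ shed into $\Omega_n$, and $d_\pm(0)$ lie outside $\Omega_0$. Hence on $\overline{\mathcal O}$, for $n\le N$,
$$\mathfrak f(\Omega_n)\le\alpha^{-1/2}\alpha_n^6,\qquad\sup_x\rho^\circ(\Omega_n)\le\nu(\Omega_n)\le C\alpha_n^4,\qquad\tfrac12\alpha_{n(j)}\le m_j\le\alpha_{n(j)}. \tag{16}$$
In particular $\rho(\mathbb R)\le C_0\alpha$. So (5) defines $W$, with $|W-V_0|\le2\sqrt\alpha$, and the quantities $Q,H,M,\Gamma$ are defined.

## 5. The feedback map

For $Y\in\overline{\mathcal O}$ we define a new tuple $\hat Y$. Put $\hat b=c$ and $\hat W^0=W^0+V(0)-W^{\rm in}(0)$. These satisfy the constraints of $\mathcal K$. At each $x$, put
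$$\hat q_n=\int\chi_n\,dQ\quad(n\ge1),\qquad\hat q_0=Q(\mathbb R)+\int\lambda^*d(g_++g_-)+|\dot U|.$$
Define $\hat r_j$ by (12), with $\hat q_n$ in place of $q_n$. Let
$$f_j(t)=K(t-A_j')\big(\gamma c(t)^2+c(A_j')^2\big)-K(t-A_j)\big(\gamma c(t)^2+c(A_j)^2\big),$$
and let $a^*$ solve the analogue of (10) without removal:
$$a^*=\mathcal La^*+C_1\hat q_N+\sum_j\hat r_jf_j-\Gamma.$$
With $\tilde a=a^*/(2\gamma Pc)$, choose the flip rates to cancel (11):
$$\begin{gathered}
2c\hat\lambda_+=\tilde a-H,\qquad2c\hat\lambda_-=\tilde a+H+M,\\
2c(A_j)\hat\ell_j=m_j(\tilde a+H+M)(A_j)-\hat r_j\big(c(A_j)-c(A_j')\big).
\end{gathered} \tag{17}$$
The main point is that these rates are nonnegative. We begin with the effect of one eraser, which is where $\gamma\ge5/3$ is needed.

**Lemma 3.** Let $j$ be active, of class $n$. Put $z=m_j/(2\gamma P(A_j))$, and define $E_j$ by
$$E_j(t)=f_j(t)+2zK(t-A_j)E_j(A_j).$$
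Then $0\le E_j\le C_0$, and $E_j=0$ for $t\ge A_j+4h$. For $t\le A_j-h$, the function $E_j$ equals a constant $E_j^-\in[\alpha_n^2/C_0,C_0\alpha_n^2]$. Moreover,
$$0\le\frac{zE_j(A_j)}{c(A_j)}-\big(c(A_j)-c(A_j')\big)\le C_0\alpha_n^2. \tag{18}$$

*Proof.* Write $c_1=c(A_j)$ and $c_2=c(A_j')$. By definition, $E_j^-=c_2^2-c_1^2+2zE_j(A_j)$. For $t\ge A_j+h$ we have $E_j=f_j\ge0$. For $t\le A_j+h$,
$$E_j(t)=\big(1-K(t-A_j)\big)\big(\gamma c(t)^2+c_2^2\big)+K(t-A_j)E_j^-.$$
Evaluating at $A_j$ gives
$$(1-z)E_j^-=(1+z)c_2^2-(1-\gamma z)c_1^2.$$
The middle expression in (18) equals $[E_j^--(c_1-c_2)^2]/(2c_1)$.

By (16), the other mass within distance $5h$ of $A_j$ is $O(\alpha_n^4)$. Therefore (5) gives
$$\frac{c_2^2}{c_1^2}=\frac{1-z}{1+\gamma z}+O(\alpha_n^4).$$
Without this error term we would have exactly
$$E_j^-=\frac{(\gamma^2-1)z^2c_1^2}{(1-z)(1+\gamma z)},\qquad
\frac{E_j^-}{(c_1-c_2)^2}=\frac{\gamma-1}{\gamma+1}\Big(1+\frac{c_1}{c_2}\Big)^2\ge1+\frac z{C_0},$$
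because $(\gamma-1)/(\gamma+1)\ge1/4$. Thus $E_j^--(c_1-c_2)^2\ge z^3/C_0-C\alpha_n^4$. Since $z$ is comparable to $\alpha_n$, all assertions follow for small $\alpha$. ∎

Put $p_n=\sum_{l\ge\max(n,0)}\hat q_l$ and $\tilde p_n=p_{n-2}+\alpha_N^6p_0$.

**Lemma 4.** If $C_1$ is large, then $\hat\lambda_\pm\ge0$ and $\hat\ell_j\ge0$. At each $x$, and for $n\le N$,
$$a^*(-\infty)\ge\frac{C_1}{C_0}\hat q_0,\qquad\sup_{t\le9/2}|a^*|\le Cp_0,\qquad\sup_t|a^*|\le C\Big(p_0+\sum_j\hat r_j\Big), \tag{19}$$
$$\Big(\hat\lambda_+\rho_+^\circ+\hat\lambda_-\rho_-^\circ+\sum_j\hat\ell_j\delta_{A_j}\Big)(\Omega_n)\le C\tilde p_n, \tag{20}$$
$$\hat\ell_j\le C\alpha_{n(j)}\big(p_0+M(A_j)\big)+C\hat q_{n(j)}. \tag{21}$$

*Proof.* Terms containing $\hat r_j$ involve only active erasers. Put
$$\bar a(t)=C_1\hat q_N+\sum_{A_j\ge t+h}\hat r_jE_j^--\Gamma(t),\qquad a^0(t)=\bar a(t)+\sum_{A_j<t+h}\hat r_jE_j(t).$$

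*Lower bounds.* Given $t$, let $n$ be the least index in $\{0,\dots,N-1\}$ with $s(t)\le s_n$, or let $n=N$ if there is none. Then $[t-2h,\infty)\subset\Omega_{n-2}$, so $\hat q_n\ge Q([t-2h,\infty))$. If $n<N$, an eraser of class $n$ with $\psi_n=1$ lies above $t+h$. By Lemma 3 and (6), in either case,
$$\bar a(t)\ge(C_1/C_0-C_0)\hat q_n\ge2\gamma Pc\,|H(t)|, \tag{22}$$
once $C_1$ is large.

By the definition of $E_j$, the remainder $a^1=a^*-a^0$ solves
$$a^1=\mathcal La^1+K*\frac{\mathfrak m}{\gamma P},\qquad\mathfrak m=a^0\rho^\circ+\sum_j\bar a(A_j)m_j\delta_{A_j}\ge0.$$
Hence $a^1\ge0$. Also $a^*(A_j)=(\bar a+a^1)(A_j)+\hat r_jE_j(A_j)$. Now (22) and (18) give nonnegativity of all rates in (17), and the first inequality in (19).

*Upper bounds.* Active erasers in $\Omega_n$, or within distance $4h$ of it, have class at least $n-1$. For these erasers, $\sum_j\hat r_j\alpha_{n(j)}^2\le Cp_{n-1}$. Together with (6), this gives $\bar a\le Cp_{n-1}$ on $\Omega_n$.

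Each term of $a^0-\bar a$ is at most $C_0\hat r_j$. It is supported within $4h$ of $A_j$, where $\rho^\circ$ has mass $O(\alpha_{n(j)}^4)$. Hence $\mathfrak m(\Omega_n)\le Cp_{n-1}$. For $t\in\Omega_n$, the Neumann series gives
$$a^1(t)\le C\sum_{l\ge0}2^{-l}\,\mathfrak m([t-(l+1)h,\infty))\le Cp_{n-2}+C2^{-2^{-N}/h}p_0\le C\tilde p_n,$$
provided $h$ is small. This proves the rest of (19). Substituting these bounds into (17), and using (18) and $M\rho_-\le C_0Q$, gives (20) and (21). ∎

### Matching with the leading shock

Given measures $R_\pm$, with $R=R_++R_-$, let $a^R$ solve
$$a^R=\mathcal La^R-\int K(t-t')(\gamma c^2+c'^2)R(dt').$$
Define the linear map
$$\mathcal B(R_+,R_-)=\Big(a^R(-\infty)+\gamma c(-\infty)^2R(\mathbb R),\ \int c\,d(R_+-R_-)-\int\frac{a^R\,dJ}{2\gamma Pc},\ R(\mathbb R)\Big).$$
Since $\|\mathcal L\|\le C_0\alpha$, for $R_\pm\ge0$ this equals $\sum_iR_i(\mathbb R)e_i(V_0)+O(\sqrt\alpha\,R(\mathbb R))$.

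If $\gamma>5/3$, define $\hat w,\hat y_\pm$ by the $3\times3$ linear system
$$\Phi_k\hat w+\Phi_U\dot U=a^*(-\infty)e_0+\mathcal B(\hat y_+\delta_\beta+\lambda^*g_+,\ \hat y_-\delta_\beta+\lambda^*g_-). \tag{23}$$
By (3), it has the unique solution
$$(\hat w,\hat y_+,\hat y_-)=a^*(-\infty)\big[\mu_0^{-1}(1,\mu_+,\mu_-)+O(\sqrt\alpha)\big]+O(\hat q_0).$$
Here the $\mu$'s are evaluated at $(\bar u,k_0)$, and the implied constants do not depend on $C_1$. By (19), all three components are nonnegative if $C_1$ is large.

If $\gamma=5/3$, put $\hat y_\pm=0$ and define $\hat w$ by
$$dS(V)\big[\Phi_k\hat w+\Phi_U\dot U\big]=\gamma a^*(-\infty)/\tau^{\rm in}. \tag{24}$$
Then $\hat w\ge(C_1/C_0-C_0)\hat q_0$. For large $C_1$, it follows that $\hat w\ge0$ and that the bracket has components of signs $\ge0,\ge0,\le0$ along $e_0,e_+(V),e_-(V)$ respectively.

This fixes $C_1$. In both cases, $\hat w+\hat y_++\hat y_-\le Cp_0$.

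### Compactness

For fixed $\alpha,N,h$, the outputs at $x$ depend only on $x$ and on the values at $x$ of $\rho^\circ_\pm,g_\pm,m_j,A_j,W^\infty,k,\beta,s$. They do not involve the pointwise values of the input rates.

The outputs are obtained by integrating Lipschitz kernels and solving uniformly invertible linear equations. They are therefore Lipschitz functions of these data, with the bounded Lipschitz norm on measures. By (16), they have a bound independent of $\Theta$, and we take $\Theta$ larger than that bound.

The listed data are Lipschitz in $x$, uniformly on $\overline{\mathcal O}$, so the outputs are equi-Lipschitz. Thus $Y\mapsto\hat Y$ is a continuous compact map from $\overline{\mathcal O}$ to $\mathcal K$.

## 6. Existence of a fixed point

We use the Leray–Schauder alternative [6]. Let $\mathcal K$ be convex, let $\mathcal O\subset\mathcal K$ be relatively open, and let $Y_0\in\mathcal O$. Then a compact map $\overline{\mathcal O}\to\mathcal K$, $Y\mapsto\hat Y$, has a fixed point unless
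$$Y=\vartheta\hat Y+(1-\vartheta)Y_0 \tag{25}$$
for some $Y\in\partial\mathcal O$ and $0<\vartheta<1$.

**Lemma 5.** For small $\alpha$, every $Y\in\overline{\mathcal O}$ satisfying (25) with $0<\vartheta\le1$ lies in $\mathcal O$. Hence a fixed point exists.

*Proof.* Every rate equals $\vartheta$ times the corresponding output. Also $\vartheta|ic-i'c'|\le|ib(t)-i'b(t')|$.

*Interactions.* The difference $\Delta(x)$ of any two $\pm$ curves is monotone, so $\int\phi(\Delta)|\dot\Delta|\,dx\le1$. Thus each ordered pair of births or erasers contributes at most the product of its masses to $\vartheta\int Q(\mathbb R)\,dx$.

A birth that takes part in an interaction in $\Omega_n$ lies in $\Omega_{n-1}$, since $s$ is nonincreasing along curves. An eraser has zero interaction with itself. It stays more than $h$ away from the other erasers, from the early mass, and from shed mass that has not flipped, since $-$ curves move apart. So erasers interact only with mass born by a flip. By (16),
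$$\vartheta\int_0^LQ(\Omega_n)\,dx\le C\nu(\Omega_{n-1})^2+C\alpha\,\mathfrak f(\Omega_{n-1})\le C\alpha^{1/2}\alpha_n^6. \tag{26}$$
The early mass interacts only with itself, and its births total at most $\alpha^5$. Hence $\vartheta\int Q(\{t<9/2\})\,dx\le C\alpha^{10}$.

*Early mass.* We have $\vartheta\int p_0\le C\alpha^6$. Then (17), (19) and (22) give $\mathfrak f_{\rm e}\le C\alpha^{10}$. The mass balance in (13) gives
$$\|d_+(0)\|+\|d_-(0)\|\le\int(y_++y_-)+\mathfrak f_{\rm e}\le C\alpha^6.$$
Also $\int w\le C\alpha^6$.

*The functions $q_n$.* The total mass removed through $\lambda^*$ is at most $\mathfrak f_{\rm e}$, and $\int|\dot U|\le C\alpha^7$ by (4). With (26), this gives $\int q_n\le C\alpha^{1/2}\alpha_n^6$ for all $0\le n\le N$.

*Flips.* By (20),
$$\int\chi_n\,d\mathfrak f\le C\vartheta\int\tilde p_{n-3}\le C\alpha_n^6.$$
The $+$ curves cross $A_j$ transversally, so $\int M(A_j)\,dx\le C\alpha^4$. Then (21) gives $\int\ell_j\le C\alpha^4\alpha_{n(j)}$.

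For small $\alpha$, all inequalities in (15) are therefore strict. ∎

### Properties of the fixed point

Now $b=c$, so (8)–(11) apply. By (14), $a=a^*+a^R$. From (12) and (13),
$$F_+-F_-=-2\lambda_+\rho_+^\circ+2\lambda_-\rho_-^\circ+\sum_j\big[2\ell_j\delta_{A_j}+r_j(\delta_{A_j}-\delta_{A_j'})\big]-R_++R_-.$$
Insert this and (17) into (11). The eraser terms reduce to $\sum_jr_jc(A_j')(\delta_{A_j}-\delta_{A_j'})$, and we obtain
$$\mathcal M=\frac{a^RJ}{2\gamma Pc}-c(R_+-R_-)+O_*\Big(hQ(\mathbb R)+h\sum_jr_j\Big). \tag{27}$$

It follows that $\dot P^{\rm in}=R(\mathbb R)$ and $\dot v^{\rm in}=-\mathcal M(\mathbb R)$ are the corresponding components of $\mathcal B$. Equation (9) at $t=-\infty$ gives $\dot\tau^{\rm in}=a(-\infty)+\gamma c(-\infty)^2\dot P^{\rm in}$. Together with $\hat W^0=W^0$, this yields
$$\dot W^{\rm in}=a^*(-\infty)e_0+\mathcal B(R_+,R_-),\qquad W^{\rm in}(0)=V(0). \tag{28}$$

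The preceding estimates also give
$$\int_0^L\Big(Q(\mathbb R)+\sum_jr_j+R(\mathbb R)+\|F_+\|+\|F_-\|+\sup_t|a|\Big)dx\le C\alpha^4. \tag{29}$$
By (8), (9) and $v_x=-\phi*(c^2\rho)-K*\mathcal M$, the quantity $|W_x|$ is bounded by $C$ times the sum of $\dot\tau^\infty$, $\phi*\rho$ and the integrand in (29). All $\pm$ curves cross horizontal lines transversally, so $\int(\phi*\rho)(t,x)\,dx\le C\alpha$. Therefore
$$\sup_tTV_x(W)+\sup_xTV_t(W)\le C\alpha. \tag{30}$$
Finally,
$$W=W^\infty\ \text{ for }t\ge11,\qquad TV(W^\infty)\le C_1\alpha_N^6. \tag{31}$$

## 7. Proof of Theorem 2

Fix $\alpha$, and let $N\to\infty$ with $h=h_N\to0$ sufficiently fast. By (30), (4) and Helly's theorem, we may pass to a subsequence along which:

- $W$ converges in $L^1_{\rm loc}$ to a BV function $W_*$;
- $k$ and $\beta$ converge pointwise and uniformly, respectively, to $k_*$ and $\beta_*$;
- $U_h(\beta(x),x)$ converges pointwise to a function $U_*(x)$.

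Then $V\to V_*=\Phi(U_*,k_*)$ and $\dot\beta_*=\sigma(U_*,k_*)$. By (4),
$$\int_0^L|U_h(\beta-\delta,x)-U_h(\beta,x)|\,dx\le C\delta\qquad(0<\delta<\tfrac12),$$
so $U_*$ is the trace of $U$ on $t=\beta_*(x)$ from below. The pressure of $W_*$ is nondecreasing in $t$. By (31), $W_*$ is constant for $t\ge11$.

### The case $\gamma>5/3$

The measure $R$ is supported in $t\le\beta$. The Neumann series gives $|a^R(t)|\le C2^{-(t-\beta)/h}R(\mathbb R)$ for $t\ge\beta$. By (14), (27) and (29), Lemma 2 applies in $\{t>\beta_*(x)\}$. So $W_*$ solves (1) there.

By (23) and (28), $W^{\rm in}=V$. Each $\pm$ curve spends an $x$-length at most $C(\delta+h)$ in the layer $-h\le t-\beta\le\delta+h$. Below this layer only $g_\pm$ are present, and they are removed at rate $1/h$. Hence, for small $\delta>0$,
$$\int_0^L|W(\beta+\delta,x)-V(x)|\,dx\le C\int_0^L\rho((-\infty,\beta+\delta+h])\,dx\le C(\delta+h).$$
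Thus $V_*$ is the trace of $W_*$ from above.

Define $u=U$ below $\beta_*$ and $u=W_*$ above it. The Rankine–Hugoniot relations hold across $\beta_*$, and the pressure increases there. By Lemma 1, $u$ satisfies the entropy inequalities.

Each horizontal line meets $\beta_*$ at most once. So both $TV(u(t))$ and $\|u(t)-\bar u\|_\infty$ are at most
$$|V_0-\bar u|+C\sqrt\alpha\le\eta.$$
The equations and the BV bound give Lipschitz continuity in time with values in $L^1$. Finally, $u(0)=u_0$, and $u$ is constant for $t\ge11$.

### The case $\gamma=5/3$

Here $y_\pm=0$, so there is no early mass and $R=0$. By Lemmas 1 and 2, $W_*$ is an entropy solution on all of $\mathbb R\times(0,L)$. By (24) and (28), for $t\le4$ it is a steady state with constant pressure, constant velocity and entropy $S(V_*(x))$.

It remains to connect the leading shock to such a steady state. We do this before passing to the limit, by a smooth version of the second stage of the construction in [5, Section 5]. Recall that $V\in C^1$, $\beta\in C^2$ and $\int|\dot V|\le C\alpha$. By (24),
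$$\dot V=z_0e_0+z_+e_++z_-e_-,\qquad z_0,z_+\ge0\ge z_-.$$
Extend $\beta$ and $V$ slightly beyond $L$, keeping these properties, so that $V$ is constant near the new endpoint.

In $t\ge\beta(x)$ prescribe $S=S(V(x))$, and solve
$$P_x+v_t=0,\qquad v_x+c^2P_t=0$$
in the direction of *decreasing* $x$. The data are constant at the endpoint and equal to $V$ on $t=\beta(x)$, where both characteristics are incoming. A $C^1$ solution exists as long as it stays near $V_0$ and its derivatives remain bounded [8]. It is a classical solution of (1).

Put $n_\pm=(v_t\pm cP_t)/2$ and $\varpi=\dot S/(4\gamma)\ge0$. Then
$$\partial_xn_\pm\pm\partial_t(cn_\pm)=\varpi(n_\pm-n_\mp),\qquad n_\pm\big|_{t=\beta}=\frac{\pm cz_\pm}{\dot\beta\mp c}\ge0.$$
For decreasing $x$, the source terms preserve positivity and conserve the total mass. Thus $n_\pm\ge0$ and $\int(n_++n_-)\,dt\le C\alpha$, so the solution stays within $C\alpha$ of $V_0$. Lax's classical Riccati computation along characteristics gives
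$$-D_\pm(\sqrt c\,n_\pm)=\sqrt c\Big[-\frac{\gamma+1}{2\gamma P}n_\pm^2+\varpi(n_\mp-2n_\pm)\Big]\le\varpi\sqrt c\,n_\mp .$$
By Gronwall's lemma the derivatives remain bounded, so the solution exists down to $x=0$. By finite propagation speed, $P$ and $v$ are constant for $t\ge4$.

The inflow and the sources of $n_\pm$ have total mass at most $C\alpha$. Horizontal lines and upward translates of $\beta$ are uniformly transversal to both families. Hence $\int(n_++n_-)\,dx\le C\alpha$ along all these curves. This gives a uniform BV bound, and shows that the values at $t=\beta+\delta$ are within $C\delta$ of $V$ in $L^1$.

As $N\to\infty$, a subsequence therefore converges to an entropy solution above $\beta_*$ with trace $V_*$. Glue it to $U$ as before. At $t=4$ the resulting solution has constant pressure, constant velocity and entropy $S(V_*(x))$.

For $\theta>0$ and $v_1\in\mathbb R$, the transformation
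$$(\tau,v,P)(t,x)\mapsto\big(\theta^{-1/\gamma}\tau,\ \theta^{\frac{\gamma-1}{2\gamma}}v+v_1,\ \theta P\big)\big(4+\theta^{\frac{\gamma+1}{2\gamma}}(t-4),x\big)$$
maps entropy solutions to entropy solutions and preserves $S$. Apply it to $W_*$, choosing $\theta=1+O(\sqrt\alpha)$ and $v_1=O(\sqrt\alpha)$ so that the two solutions agree at $t=4$. Their concatenation is constant by time $12$, and satisfies the same bounds as in the first case. ∎

## 8. Proof of Theorem 1

The case $\gamma<5/3$ is [5, Theorem 2], so let $\gamma\ge5/3$. Decrease $\eta$ so that the closed $\eta$-ball about $\bar u$ consists of states with $\tau,P>0$ and $S<S(u_1)$. Theorem 2 drives $u_0$ to a constant in this ball.

We finish as in [5, Section 6.3], using two moves between constant states.

- A weak smooth simple wave, entering during a unit time, crosses the interval without breaking. It preserves $S$ and changes $(v,\int c\,dP)$ by any prescribed small multiple of $(1,1)$ or $(1,-1)$.
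- A weak shock crossing the interval raises $S$ by any prescribed small positive amount.

Use simple waves to bring $(v,P)$ to their target values. Then raise $S$ to $S(u_1)$ by weak shocks, restoring $(v,P)$ after each one. Each move can be taken with total variation at most $\eta$. All states remain in a fixed compact set, so the number and duration of the moves are bounded independently of $u_0$. Waiting at $u_1$ if necessary gives a common time $T$. ∎
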